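\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Rr}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\BS}{BS}

\begin{document}
\title{Stable and Generic Blow-up for $C^{1,\alpha}$ Solutions to the Incompressible Euler Equations on $\Rr^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
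For every $0<\alpha<1/3$ we give an explicit initial velocity whose finite-time blow-up survives every perturbation that is small in $C^{1,\alpha}\cap L^2$ and has $k$-fold rotational symmetry, $k\geq k_0(\alpha)$. The norm carries no weight, and the perturbation need not be axi-symmetric, odd, or free of swirl. We deduce that blow-up occurs on an open and dense set of $k$-fold symmetric $C^{1,\alpha}$ data that decay at infinity. The same holds among axi-symmetric data, with or without swirl.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Euler equation}

We study the velocity $u$ of an ideal fluid filling $\Rr^3$:
\begin{equation}\label{E}
\partial_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0.
\end{equation}
We use the classical theory in the following form \cite{BKM,Chemin,MB}. A divergence-free $u_0\in C^{1,\alpha}\cap L^2$, $0<\alpha<1$, has a unique maximal solution $u\in L^\infty_{loc}([0,T_*);C^{1,\alpha})\cap C([0,T_*);L^2)$. This solution conserves energy. If $T_*<\infty$, then the vorticity $\omega=\curl u$ satisfies $\int_0^{T_*}\|\omega\|_{L^\infty}dt=\infty$. Several examples with $T_*<\infty$ are now known. Our concern is the size of the set of such data.

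\subsection{The vorticity equation}

If $Y$ is the flow of $u$, the equation $\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u$ gives Cauchy's formula
\begin{equation}\label{Cauchy}
\omega(Y(x_0,t),t)=\nabla Y(x_0,t)\,\omega_0(x_0).
\end{equation}
For axi-symmetric flows without swirl, $\omega=-\xi\,e_3\times x$ and the scalar $\xi$ is transported. In that class, data with compactly supported $C^\alpha$ vorticity are global when $\alpha\geq1/3$ \cite{Danchin,SWZglobal}. The flows considered here are in general not axi-symmetric, and $\xi$ will be transported only approximately.

\subsection{Statement of the Main Theorems}

Let $\X^\alpha_k$ be the space of divergence-free fields $u$ with $u(Ox)=Ou(x)$, where $O$ is the rotation by $2\pi/k$ about the $x_3$ axis, and with finite norm
\[\|u\|=\|u\|_{C^{1,\alpha}(\Rr^3)}+\|u\|_{L^2(\Rr^3)}.\]
For $k=\infty$ we mean axi-symmetric fields, with swirl allowed. Let $\mathring\X^\alpha_k$ be the closed subspace on which $\|u\|_{C^{1,\alpha}(|x|>\rho)}\to0$ as $\rho\to\infty$. It contains every element of $\X_k^\alpha$ with compactly supported vorticity.

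\begin{theorem}\label{Main}
Let $0<\alpha<1/3$. There are constants $k_0,\eps_0,T_0,C>0$ and an explicit axi-symmetric $\bar u\in C^{1,\alpha}\cap L^2$, without swirl and with compactly supported vorticity, with the following property. If $k_0\leq k\leq\infty$, $u_0\in\X^\alpha_k$ and $\|u_0-\bar u\|<\eps_0$, then $T_*\leq T_0$ and
\begin{equation}\label{rate}
\frac{1}{C(T_*-t)}\leq\|\omega(t)\|_{L^\infty}\leq\frac{C}{T_*-t},\qquad 0\leq t<T_*.
\end{equation}
\end{theorem}

\begin{theorem}\label{Generic}
Let $0<\alpha<1/3$ and $k_0\leq k\leq\infty$. The data with $T_*<\infty$ contain an open and dense subset of $\mathring\X^\alpha_k$. The same is true in the subspace of $\mathring\X^\alpha_\infty$ consisting of fields without swirl.
\end{theorem}

\begin{remark}
By the global regularity results quoted above, Theorem \ref{Main} is false for $\alpha\geq1/3$. The theorems are consistent with global regularity for smooth swirl-free data because smooth fields are not dense in $C^{1,\alpha}$.
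\end{remark}

It was observed in \cite{EGM} that $L^\infty$ cannot be replaced by $L^s$ in the Beale--Kato--Majda criterion. This failure is also stable.

\begin{corollary}\label{Cor}
Given $0<\alpha<1/3$ and $1\leq s<\infty$, one can choose $\bar u$ and the constants in Theorem \ref{Main} so that, in addition, $\sup_{t<T_*}\|\omega(t)\|_{L^s}<\infty$ whenever $\omega_0$ has compact support.
\end{corollary}

\subsection{Discussion of the Result and its Proof}

A perturbation that is merely small in $C^{1,\alpha}$ can remain a fixed fraction of the solution at every scale of the collapse. We therefore do not try to prove convergence to a self-similar profile. We look instead for a mechanism that tolerates a new error at each scale.

\subsubsection*{Many active scales}
Let $r$ be the distance to the axis and $z=x_3$. The function $\xi=(r^2z)^{-1/3}$ is invariant under the linear flow $(r,z)\mapsto(e^Sr,e^{-2S}z)$, and all of its dyadic scales produce the same strain at the origin. We multiply it by $|x|^{-\eta}$, with $\eta$ small, and restrict it to a cusp $r\leq|z|^p$. The exponent $p$ is chosen to make the vorticity exactly $C^\alpha$, which is possible precisely when $\alpha<1/3$. The strain opens the cusp at smaller and smaller scales. About $1/\eta$ scales act at any time, so the velocity is nearly linear on each scale, even when $\alpha$ is not small. The accumulated nonlinear distortion is not small, but to leading order it solves an explicit ODE on the axis.

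\subsubsection*{Three-dimensional perturbations}
After rescaling, the vertical compression destroys uniform H\"older bounds on the vorticity. We show that such bounds survive along the material surfaces that start as horizontal planes, with constants independent of $k$. These bounds force a $k$-fold symmetric solution to be nearly axi-symmetric when $k$ is large. No linearized operator has to be analyzed.

We do not remove the symmetry altogether. It is needed to make the horizontal vorticity vanish on the axis, where the stretching is much faster than \eqref{rate}. The cases of small $k$ and of no symmetry are left open.

\subsection{Previous Works}

Elgindi \cite{E} found self-similar $C^{1,\alpha}$ blow-up for small $\alpha$. Elgindi, Ghoul and Masmoudi \cite{EGM} proved that it is stable, and thereby obtained finite-energy blow-up; see \cite{ChenHou} for a parallel result with a boundary. The perturbations in \cite{EGM} are axi-symmetric, odd in $x_3$, and small in a weighted Sobolev space that forces extra vanishing at the origin. That paper asks whether blow-up persists on a neighborhood in a natural topology, and whether these restrictions can be relaxed. Theorem \ref{Main} addresses both questions, for a different datum.

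A multiscale construction for small $\alpha$ is given in \cite{CMZ}. In 2026 the range $\alpha<1/3$ was reached by Shkoller \cite{Shk}, by Chen \cite{Chen}, and by Shao, Wei, Zhang and Zhang \cite{SWZZ}. Bang and Cheskidov \cite{BC} then found one datum that works for all $\alpha<1/3$. These four works concern odd, axi-symmetric, swirl-free flows. Within that class, \cite{Shk} proves stability under perturbations of the angular profile in a weighted H\"older topology, and \cite{Chen,SWZZ} prove finite-codimensional stability in weighted spaces. Blow-up from smooth data, without force or boundary, has since been obtained in \cite{OAI,ABC,SWZswirl}; see also \cite{Zheng}. Those constructions produce particular data. We know of no earlier open set of blow-up data on $\Rr^3$ in an unweighted H\"older norm, even in the odd swirl-free class, and of no earlier genericity result.

Several of our ingredients come from earlier work. The splitting of the velocity into a linear strain and a remainder goes back to \cite{KS,E}, and the use of many scales to make the strain dominant goes back to \cite{E}. Profiles whose far field is a power of $r^2z$ close to $-1/3$ appear in \cite{SWZZ}. The accumulated strain serves as a clock in \cite{Shk}. A reduction to the axis, and the outgoing property of the rescaled flow, are central in \cite{Chen}. Section \ref{Final} uses a local, weighted form of Chemin's striated regularity \cite{Chemin}; for the three-dimensional theory see \cite{GSR,BK}. We prove the versions that we need.

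\subsection{Organization of the Paper}

Section \ref{Setup} defines $\bar u$ and reduces the main results to a stability theorem. Section \ref{Elliptic} contains the elliptic estimates. Section \ref{Laws} shows that approximate transport of $\xi$ forces blow-up. Sections \ref{Bootstrap} and \ref{Final} show that Euler solutions near $\bar u$ have this property. The appendix contains two local regularity lemmas.

\subsection{Notation}

We write $Jx=e_3\times x$, $D=\operatorname{diag}(1,1,-2)$ and $B_\rho=B(0,\rho)$. The cylindrical components of a field are $u^r,u^\theta,u^z$, and its meridional part is $u^re_r+u^ze_3$. The rotation by the angle $\phi$ is $O_\phi$, and $\av f$ is the average of a function or vector field over all rotations about the axis. A particle has a label $x_0$, with coordinates $r_0,z_0$, and a position $x$, with coordinates $r,z$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$, and we put $\chi_\rho=\chi(|x|/\rho)$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\alpha$ through the end of Section \ref{Laws}. Afterwards they may also depend on $\eta$.

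\section{The Setup}\label{Setup}

\subsection{The profile}

Fix $0<\alpha<1/3$, and let $\eta>0$ be sufficiently small in terms of $\alpha$. Set
\[p=\frac{1+3\eta}{1-3\alpha},\qquad T_0=\frac{p-1}3,\qquad m=\frac{2p+1}3,\qquad\nu=\frac{T_0}m,\]
\[R=\eta^{-6/\eta},\qquad M=\eta^{-3/5},\qquad\delta=\eta^{1/15},\qquad\delta_1=\delta^{\alpha/2}.\]
Then
\begin{equation}\label{exponents}
p(\tfrac13-\alpha)=\tfrac13+\eta,\qquad\nu(1-\alpha)=\alpha+\frac\eta m,\qquad\frac1\nu=2+\frac1{T_0},\qquad\eta^{2/3}M=\eta^{-1/3}M^{-2/3}=\delta.
\end{equation}
With $\kappa=4\pi/\int_{S^2}(r^2|z|)^{2/3}$ and $\BS=\curl(-\Delta)^{-1}$, define
\[\xi_*=\frac{\kappa\operatorname{sgn}z}{(r^2|z|)^{1/3}},\qquad\bar\xi=\xi_*\,|x|^{-\eta}\,\chi\Big(\frac r{|z|^p}\Big)\chi_R,\qquad\bar\omega=-\bar\xi\,Jx,\qquad\bar u=\BS[\bar\omega].\]
The first identity in \eqref{exponents} gives
\begin{equation}\label{profile}
|\bar\xi|+|r\partial_r\bar\xi|+|z\partial_z\bar\xi|\lesssim r^{\alpha-1}.
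\end{equation}
Since $r/|z|$ is bounded on the support, $\bar\omega\in C_c^\alpha$ and $\bar u\in\mathring\X^\alpha_\infty$. Put $\beta_0(\rho)=\min\{\rho^{-\eta/m},\rho^{-\eta}\}$.

\begin{lemma}\label{rearr}
If $1\leq s\leq7/3$ and $|E|\lesssim\rho^3$, then $\|\bar\xi\|_{L^s(E)}\lesssim\eta^{-1/3}\beta_0(\rho)\rho^{3/s-1}$.
\end{lemma}

\begin{proof}
On $\{|\bar\xi|>\Lambda\}$ we have $r^2\leq\min\{|z|^{2p},\kappa^3\Lambda^{-3}|z|^{-1-3\eta}\}$. Integrating in $z$, we see that this set has volume $\lesssim\eta^{-1}\Lambda^{-3/(1+\eta/m)}$. In spherical coordinates, the bound $|\bar\xi|\leq|\xi_*||x|^{-\eta}$ shows that its volume is also
\[\lesssim\Lambda^{-3/(1+\eta)}\int_{S^2}(r^2|z|)^{-1/(1+\eta)}\lesssim\eta^{-1}\Lambda^{-3/(1+\eta)}.\]
So the decreasing rearrangement of $\bar\xi$, evaluated at the volume $\rho^3$, is $\lesssim\eta^{-1/3}\beta_0(\rho)/\rho$. Integrate its $s$-th power, using $s(1+\eta)\leq5/2$.
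\end{proof}

\subsection{The clock}\label{clock}

Let $\xi$ be axi-symmetric with $\xi Jx\in C^\alpha_c$. We denote by $b=b[\xi]$ the field $\BS[-\xi Jx]$ minus its value at the origin, and we set
\[w(z)=b^z(ze_3),\qquad L(\rho)=-\frac{w(\rho)}{2\rho},\qquad\sigma=-\frac{w'(0)}2,\qquad\cB(z)=w'(z)-\frac{w(z)}z=z\partial_z\frac{w(z)}{z}.\]
When $\xi$ depends on time, we define
\[S=\int_0^t\sigma\,ds,\qquad\ell=e^{-S/T_0},\qquad h=\ell^m=e^{-2S}\ell=e^S\ell^p=e^{-S/\nu},\qquad a=\ell^{-\eta}.\]
Thus $\ell$ is the label at which the linear flow has just opened the cusp, $h$ is its present scale, and $a$ is the size of the vorticity there. The expected contribution of the scale $\rho$ to the strain is
\[\beta(\rho)=\beta(\rho,t)=\min\{a(\rho/h)^\alpha,\beta_0(\rho)\},\qquad\beta_+=\beta+1.\]
When the argument of $\beta$ or $L$ is omitted, it is $|x|$. The function $\rho^\eta\beta(\rho)$ is nondecreasing and $\rho^{-\alpha}\beta(\rho)$ is nonincreasing. If $h\leq1$, the two terms in the minimum cross at $\rho=h$. Also $e^{(1-\alpha)S}=ah^{-\alpha}$.

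\subsection{Stability Theorem}

We allow a second, distant solution to be present.

\begin{theorem}\label{Stability}
For all small $\eta$ there are $k_0$ and $C$, depending only on $\alpha$ and $\eta$, with the following property. Let $v_0\in\mathring\X^\alpha_1$ have lifespan greater than $T_0$. Let $n_j\to\infty$ and $k_0\leq k_j\leq\infty$, and let $u_0^j\in\X^\alpha_{k_j}$ satisfy
\[\|u_0^j-\bar u-v_0(\cdot-n_je_3)\|\to0.\]
Then $T_*(u_0^j)\leq T_0$ for all large $j$. If $v_0=0$, these solutions also satisfy \eqref{rate} and
\begin{equation}\label{pointwise}
|\omega(x,t)|\leq C\big(1+|x-Y(0,t)|^{-\eta/m}\big).
\end{equation}
\end{theorem}

\subsection{Open and dense sets of blow-up data}

Theorem \ref{Main}, together with \eqref{pointwise}, follows from the case $v_0=0$ by contradiction. Corollary \ref{Cor} follows from \eqref{pointwise} when $\eta<3/s$, since the support of $\omega$ has constant volume.

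For Theorem \ref{Generic}, let $\mathcal U$ be a nonempty open subset of the space in question. We must find in $\mathcal U$ an interior point of the blow-up set. If $\mathcal U$ contains no global datum, any point will do. Otherwise let $v_0\in\mathcal U$ be global, and choose $s>0$ so that $v_0+s\bar u(\cdot+ne_3)\in\mathcal U$ for all $n$. Multiplying a datum by a positive number only rescales time, so Theorem \ref{Stability} applies to $v_0/s$. It shows that $\bar u+s^{-1}v_0(\cdot-ne_3)$ is an interior point of the blow-up set for large $n$, since otherwise there would be a sequence of global data satisfying its hypothesis. Translating and multiplying by $s$ finishes the proof.

The rest of the paper proves Theorem \ref{Stability}.

\section{Elliptic Estimates}\label{Elliptic}

Let $\mathcal C_\rho=\{r\leq2|z|,\ \rho/4\leq|x|\leq4\rho\}$, and define
\[\cI_\rho(f)=\int_{\Rr^3}|f|\min\Big\{\frac1{\rho|y|},\frac\rho{|y|^3}\Big\}dy,\qquad\cP_\rho(f)=\sup_{\mathcal C_\rho}\rho^\alpha r^{1-\alpha}|f|,\qquad\cQ_\rho(f)=\rho^{1-\frac3{2+\alpha}}\|f\|_{L^{2+\alpha}(B_{4\rho})}.\]
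None of these increases when $f$ is replaced by $\av f$. Moreover,
\begin{equation}\label{dyadic}
\cI_\rho(f)\lesssim\sum_{n\in\mathbb Z}2^{-|n|}(2^n\rho)^{-2}\|f\|_{L^1(2^{n-1}\rho\leq|y|\leq2^n\rho)}.
\end{equation}

\begin{lemma}\label{ell1}
Let $b=b[\xi]$. For $|x|\leq\rho$,
\begin{equation}\label{ellA}
|b(x)-L(\rho)Dx|\lesssim\rho\,(\cI_\rho+\cQ_\rho)(\xi).
\end{equation}
For $r\leq|z|=\rho$ and $1/2\leq z'/z\leq2$,
\begin{equation}\label{ellB}
\begin{aligned}
\Big|\frac{b^r}r+\frac{w'(z)}2\Big|+\Big|\frac{b^z-w(z)}z\Big|&\lesssim(r/\rho)^\alpha(\cI_\rho+\cP_\rho)(\xi),\\
|w'(z')-w'(z)|&\lesssim|z'/z-1|^\alpha(\cI_\rho+\cP_\rho)(\xi).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Split $\xi$ at $|y|=4\rho$. After integrating in the angle, the velocity of the inner part is bounded by
\[\iint\frac{|\xi(r',z')|}{|(r,z)-(r',z')|}\,r'dr'dz'\lesssim\rho\,\cQ_\rho(\xi),\]
by H\"older's inequality, because the exponent dual to $2+\alpha$ is less than $2$. The velocity of the outer part has second derivatives $O(\cI_\rho/\rho)$ in $B_\rho$. By symmetry, its gradient at the origin is a multiple of $D$. This proves \eqref{ellA} with some constant in place of $L(\rho)$. Evaluating at $\rho e_3$ identifies that constant up to the allowed error.

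For \eqref{ellB}, regard $r$ as the radial variable of $\Rr^4$, and let $\Phi=(-\Delta)^{-1}\xi$ in $\Rr^5$. Then $b^r=r\Phi_z$ and $b^z=2\Phi(0)-2\Phi-r\Phi_r$. The integral of $|\xi|1_{\mathcal C_\rho}$ over any five-dimensional ball of radius $s$ is $\lesssim\cP_\rho\rho^{-\alpha}s^{4+\alpha}$. By summing over dyadic shells, this part contributes $O(\cP_\rho\rho^{-\alpha})$ to $[\nabla\Phi]_{C^\alpha}$. The rest of $\xi$ contributes $O(\cI_\rho/\rho)$ to $\nabla^2\Phi$ on $\{r\leq|z|,\ \rho/2\leq|z|\leq2\rho\}$. Since $\Phi_r=0$ on the axis, \eqref{ellB} follows.
\end{proof}

\begin{lemma}\label{ell2}
We have $\cB(z)=\int\mathcal K(z,y)\xi(y)dy$ for a kernel that is axi-symmetric in $y$ and satisfies
\[\int|\mathcal K(z,y)f(y)|dy\lesssim(\cI_{|z|}+\cP_{|z|})(f),\qquad\int\mathcal K(z,y)\xi_*(y)dy=3\qquad(z\neq0).\]
\end{lemma}

\begin{proof}
Let $G(z,y)=-\frac1{4\pi}(y_1^2+y_2^2)|y-ze_3|^{-3}$ and $G_1=(G(z,y)-G(0,y))/z$. The Biot--Savart law gives $w(z)/z=\int G_1\xi$, so $\mathcal K=z\partial_zG_1=\partial_zG-G_1$. Put $\rho=|z|$. On $B(ze_3,\rho/2)\subset\mathcal C_\rho$ we have $|\mathcal K|\lesssim|y-ze_3|^{-2}$, and the integral of $|y-ze_3|^{-2}r^{\alpha-1}$ over this ball is $O(\rho^\alpha)$. Elsewhere $|\mathcal K|\lesssim\min\{(\rho|y|)^{-1},\rho|y|^{-3}\}$. This proves the bound.

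The function $F(z,\Lambda)=\int_{|y|<\Lambda}G_1\xi_*$ is homogeneous of degree zero, so $z\partial_zF=-\Lambda\partial_\Lambda F$. Letting $\Lambda\to\infty$ gives
\[\int\mathcal K\xi_*=-\int_{S^2}\partial_zG(0,y)\xi_*(y)=\frac{3\kappa}{4\pi}\int_{S^2}(r^2|y_3|)^{2/3}=3.\qedhere\]
\end{proof}

\section{Derivation of the laws}\label{Laws}

This section does not use the Euler equation. Let $b(t)=b[\xi(t)]$ for $0\leq t\leq T$, with $\nabla b\in C_tL^\infty\cap L^\infty_tC^\alpha$. Let $U$ be a continuous vector field, $C^1$ in space, with $\nabla U\in C_tL^\infty$. Suppose that its flow $Y$ preserves volume on the support of $\bar\xi$, and put $\xi^\flat=\bar\xi\circ Y^{-1}$. Assume that
\begin{equation}\label{H}
|\xi-\av{\xi^\flat}|\leq\eta\,\beta\,r^{\alpha-1}|x|^{-\alpha},\qquad|U^r-b^r|+|U^z-b^z|\leq\eta^2\beta_+\,r.
\end{equation}
In particular the axis is invariant. Write $Y(z_0e_3,t)=Z(z_0,t)e_3$ and $Z'=\partial_{z_0}Z$. Then $\partial_tZ=w(Z)$.

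\begin{proposition}\label{core}
Under these assumptions $T<T_0$, and the following hold on $[0,T]$ with $C=C(\alpha,\eta)$.
\begin{enumerate}
\item[(a)] $a/\eta\leq\sigma\leq2p^2a/\eta$.
\item[(b)] $|\rho L'(\rho)|\leq C\beta(\rho)$, $\ |b-LDx|\leq C\beta|x|$, and $|b^r/r-L|\leq C\beta$.
\item[(c)] $\frac d{dt}\log(|Y|/h)\geq\sigma/(2T_0)$ for $x_0\neq0$, and $0.9\leq|Y|/|x_0|\leq1.1$ for $|x_0|\geq R$.
\item[(d)] $r\leq C(|x|/h)^{p-1}|z|$ on $\overline{B_h}\cap\operatorname{supp}\xi^\flat$, and $\sup r|\xi^\flat|\geq a/C$.
\item[(e)] $Z'\leq C$ and $|Z'(z_0)-Z'(0)|\leq C(|Z(z_0)|/h)^\alpha$.
\end{enumerate}
\end{proposition}

\subsection{The trapped regime}

Write $\lambda=|z_0|$. We measure the distortion of the axis by $q=(z_0Z'/Z)^{1/3}$, which satisfies
\begin{equation}\label{qeq}
\partial_tq=\tfrac13q\,\cB(Z),\qquad\log\frac{Z(z_0)}{z_0e^{-2S}}=\int_0^{z_0}(q(s)^3-1)\frac{ds}s.
\end{equation}
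Let $\tau(\lambda)\in[0,\infty]$ be the first time at which $\ell\leq\lambda$. We will compare $q$ with
\[\bar q(\lambda,t)=1+\lambda^{-\eta}(t-\tau(\lambda))_+.\]
Put $\vartheta=r/|z|$. A particle off the axis is \emph{young} at time $t$ if $\vartheta\leq2M$ on $[0,t]$, and \emph{old} otherwise. It is a \emph{profile particle} if $x_0\in\operatorname{supp}\bar\xi$. We propagate the following conditions.
\begin{enumerate}
\item[(B1)] $\ell^\eta+t/T_0$ is nonincreasing in time.
\item[(B2)] $|q-\bar q|\leq\frac12\min\{1,\lambda/\ell\}^\alpha$.
\item[(B3)] $e^{-t}|Z|$ is nonincreasing in time, and $|Z|\geq e^{-2p^3/\eta}\lambda e^{-2S(\min\{t,\tau(\lambda)\})}$.
\item[(B4)] Young particles satisfy $|\log(z/Z(z_0))|+|\log(r\sqrt{Z'(z_0)}/r_0)|\leq\delta_1$.
\item[(B5)] Old particles have $\vartheta\geq M$, and profile particles in $B_h$ have $\vartheta\leq M/2$.
\end{enumerate}
They hold at $t=0$. We assume them on an initial interval and improve each of them. For the two monotonicity statements, this means proving $\sigma>a/\eta$ and $w(z)/z\leq1/2$. The improved conditions extend a little further in time. Indeed, the assumed regularity bounds the time derivatives of $\log r$, $\log|x|$, $x/|x|$, $\log|Z|$, $\log Z'$ and $q/\min\{1,\lambda\}^\alpha$, and of $\log|z|$ for young particles, uniformly in the label.

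\subsection{First consequences}

By (B1), $t<T_0$, $(t-\tau(\lambda))_+\leq T_0\min\{1,\lambda\}^\eta$, and $|\lambda\tau'(\lambda)|\leq T_0\eta\lambda^\eta$ for $\lambda>\ell$. Hence
\begin{equation}\label{qbar}
1\leq\bar q\leq p,\qquad|\lambda\partial_\lambda\bar q|\lesssim\eta,\qquad\tfrac12\leq q\leq p+1.
\end{equation}
If $\lambda\lesssim\ell$, then \eqref{qeq} and (B2) give $|Z|\approx h\lambda/\ell$ and $Z'\approx e^{-2S}$. Conversely, $|Z|\lesssim h$ implies $\lambda\lesssim\ell$, because $q\geq1/2$. By (B4), a young profile particle with $\lambda\lesssim\ell$ therefore has
\begin{equation}\label{needle}
r\approx e^Sr_0,\qquad\vartheta\lesssim(\lambda/\ell)^{p-1},\qquad|x|\approx h\lambda/\ell.
\end{equation}
If $\lambda\geq\ell$, then $|Z|\approx\min\{\lambda^m,\lambda\}$ at time $\tau(\lambda)$. By (B3), $\log|Z|$ changes by $O(1/\eta)$ afterwards, so $\beta_0(|Z|)\approx\lambda^{-\eta}$. In all cases,
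\begin{equation}\label{betabar}
\beta(|Z|)\approx\bar\beta:=\min\{a(\lambda/\ell)^\alpha,\lambda^{-\eta}\}.
\end{equation}
Condition (B1) says that $a\,dt\leq-\eta T_0\,d\log\ell$. Therefore
\begin{equation}\label{intbeta}
\int_0^t\bar\beta\lesssim1,\qquad\text{and}\qquad\int_0^t\bar\beta\lesssim\sqrt\eta\,\min\{1,\lambda/\ell\}^\alpha\quad\text{if }\lambda\leq e^{2/\sqrt\eta}\ell.
\end{equation}

We next bound the vorticity. A young particle has $r^2|z|\approx r_0^2\lambda$ and $|z|\leq|x|\leq3M|z|$. Since $M^\eta\lesssim1$, it has $\beta(|z|)\lesssim\beta(|x|)$. If $\lambda\geq\ell$, this gives $|\xi^\flat|\lesssim\lambda^{-\eta}|\xi_*|\lesssim\beta|\xi_*|$. If $\lambda\leq\ell$, then \eqref{profile} and \eqref{needle} give $|\xi^\flat|\lesssim ah^{-\alpha}r^{\alpha-1}\lesssim\beta r^{\alpha-1}|x|^{-\alpha}$. The old profile particles lie in $\{\vartheta\geq M\}\setminus B_h$. The set $B_\rho\cap\{\vartheta\geq M\}$ has volume $O(\rho^3/M)$, so Lemma \ref{rearr} and (B5) give
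\begin{equation}\label{flat}
\|\xi^\flat\|_{L^1(B_\rho\cap\{\vartheta\geq M\})}\lesssim\delta\beta(\rho)\rho^2,\qquad\cQ_\rho(\xi^\flat1_{\vartheta\geq M})\lesssim\eta^{-1/3}\beta(\rho).
\end{equation}
Note that $(2+\alpha)(1-\alpha)<2$, so $r^{\alpha-1}\in L^{2+\alpha}_{loc}$. With \eqref{H} and \eqref{dyadic}, we conclude that
\begin{equation}\label{IPQ}
\rho^{-2}\|\xi^\flat\|_{L^1(B_\rho)}+(\cI_\rho+\cP_\rho)(\xi)\lesssim\beta(\rho),\qquad\cQ_\rho(\xi)\lesssim\eta^{-1/3}\beta(\rho).
\end{equation}
Section \ref{Elliptic} now yields
\begin{equation}\label{crude}
|\cB(z)|\lesssim\beta(|z|),\qquad|\rho L'(\rho)|\lesssim\beta(\rho),\qquad|b-LDx|\lesssim\eta^{-1/3}\beta|x|.
\end{equation}

We record three consequences. First, \eqref{qeq} and \eqref{intbeta} give
\begin{equation}\label{early}
|q-1|\lesssim\sqrt\eta\,\min\{1,\lambda/\ell\}^\alpha\qquad\text{if }\lambda\leq e^{2/\sqrt\eta}\ell.
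\end{equation}
Second, in this range \eqref{qeq} then gives $|Z|\approx\lambda e^{-2S}=\lambda\ell^{m-1}$. Apply this at the first time when $\lambda\geq e^{1/\sqrt\eta}\ell$, or use $|Z|=\lambda$ if that time is $0$. By (B3),
\begin{equation}\label{opened}
|Z|\lesssim e^{-(m-1)/\sqrt\eta}\lambda^m\qquad\text{if }\lambda\geq e^{1/\sqrt\eta}\ell.
\end{equation}
Third, \eqref{crude} gives $w(z)/z=-2L(|z|)+O(\eta^{-1/3}\beta(|z|))$ for both signs of $z$. So $y=\log|Z(\lambda)/Z(-\lambda)|$ satisfies $|\dot y|\lesssim\bar\beta(|y|+\eta^{-1/3})$, and $|y|\lesssim\eta^{-1/3}$. Since $q\geq1/2$, any two nonzero labels on the axis satisfy
\begin{equation}\label{mirror}
|\log(\lambda'/\lambda)|\lesssim\big|\log|Z(z_0')/Z(z_0)|\big|+\eta^{-1/3}.
\end{equation}

\subsection{The law on the axis}

Call $\lambda$ \emph{active} if $e^{2/\sqrt\eta}\ell\leq\lambda\leq\sqrt R$. Let $e(\lambda,t)$ be the supremum of $|q-\bar q|$ over the labels $z_0'$ with $|\log(\lambda'/\lambda)|\leq\eta^{-1/2}$. We claim that for active $\lambda$,
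\begin{equation}\label{law}
\cB(Z(z_0))=\frac{3\lambda^{-\eta}}{\bar q(\lambda)}\big(1+O(\delta_1+e)\big).
\end{equation}
Let $\rho=|Z(z_0)|$, and consider a particle $x$, with label $x_0'$, in the region $\{\vartheta<M,\ \eta\rho\leq|x|\leq\rho/\eta\}$. It is young. By (B4) and \eqref{mirror}, $|\log(\lambda'/\lambda)|\leq\eta^{-1/2}$. Hence $|x_0'|\leq3M\lambda'\leq R/2$. By \eqref{opened},
\[(r_0')^2\lambda'\approx r^2|z|\lesssim M^2e^{-3(m-1)/\sqrt\eta}(\lambda')^{2p+1},\]
so $r_0'\leq(\lambda')^p/2$. Thus both cut-offs in $\bar\xi$ equal $1$ at $x_0'$. By (B4) and \eqref{qbar},
\[\xi^\flat(x)=|x_0'|^{-\eta}\xi_*(x_0')=\frac{|x_0'|^{-\eta}}{q(z_0')}\xi_*(x)(1+O(\delta_1))=\frac{\lambda^{-\eta}}{\bar q(\lambda)}\xi_*(x)\big(1+O(\delta_1+e)\big).\]
Let $f=\xi^\flat-\lambda^{-\eta}\bar q(\lambda)^{-1}\xi_*$. The region just considered contains $\mathcal C_\rho$, and it contributes $O((\delta_1+e)\lambda^{-\eta})$ to $(\cI_\rho+\cP_\rho)(f)$. By \eqref{dyadic} and \eqref{flat}, the set $\{\vartheta\geq M\}$ contributes $O(\delta\lambda^{-\eta})$. By \eqref{IPQ}, the radii outside $[\eta\rho,\rho/\eta]$ contribute $O(\eta^{1-\alpha}\lambda^{-\eta})$. Finally, \eqref{H} gives $(\cI_\rho+\cP_\rho)(\xi-\av{\xi^\flat})\lesssim\eta\lambda^{-\eta}$. Lemma \ref{ell2} proves \eqref{law}.

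At active times, $\partial_t\bar q=\lambda^{-\eta}$ and so $|\partial_t(q-\bar q)|\lesssim(\delta_1+e)\partial_t\bar q$. At other times $|\partial_t(q-\bar q)|\lesssim\bar\beta$. These other times contribute $O(\sqrt\eta)$ in total, by \eqref{intbeta} and $R^{-\eta/2}=\eta^3$. Let $\Lambda\geq1$, and let $E=\sup e^{-\Lambda\bar q}|q-\bar q|$, taken over all labels and times. By \eqref{qbar}, $e(\lambda,t)\lesssim Ee^{\Lambda\bar q(\lambda,t)}$ provided $\Lambda\sqrt\eta\leq1$. Integration in time gives $E\lesssim\delta_1+E/\Lambda$. Choosing $\Lambda$ large in terms of $\alpha$, we obtain
\begin{equation}\label{qclose}
|q-\bar q|\lesssim\delta_1.
\end{equation}
Together with \eqref{early}, this improves (B2).

Since $w$ is bounded, we recover $w(z)/z$ by integrating $\cB(z)\,dz/z$ from infinity. In terms of labels, $dz/z=q^3d\lambda/\lambda$. Use \eqref{law} and \eqref{qclose} for active labels, and \eqref{crude} for the others. With $\lambda_*=\max\{\lambda,\ell\}$, the inactive labels contribute $O(\eta^{-1/2}\lambda_*^{-\eta}+\eta^2)$, and we find
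\begin{equation}\label{strain}
-\frac{w(Z)}{2Z}=\frac32\int_{\lambda_*}^\infty s^{-\eta}\bar q(s)^2\frac{ds}s+O\Big(\frac{\delta_1}\eta\lambda_*^{-\eta}+\eta^2\Big).
\end{equation}
The integral lies between $\lambda_*^{-\eta}/\eta$ and $p^2\lambda_*^{-\eta}/\eta$. Letting $\lambda\to0$ gives (a) with strict inequalities, which improves (B1). We also get $w(z)/z\leq O(\eta^2)$. After time $\tau(\lambda)$, the quantity $\log|Z|$ decreases by at most $4p^2T_0/\eta+O(1)$. Since $4p^2T_0<\frac43p^3$, this improves (B3). Finally, \eqref{strain} gives
\begin{equation}\label{Lbounds}
c\,\beta(\rho)/\eta-O(\eta^2)\leq L(\rho)\leq(1+O(\delta_1))\sigma,\qquad c=c(\alpha)>0.
\end{equation}

\subsection{The law off the axis}

Put $\Theta=\vartheta^\alpha+\vartheta$. For $\vartheta\leq2M$ we have
\begin{equation}\label{cone}
\Big|\frac{b^r}r+\frac{w'(z)}2\Big|+\Big|\frac{b^z-w(z)}z\Big|\lesssim\eta^{-1/3}\beta\,\Theta.
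\end{equation}
For $\vartheta\leq1$ this is \eqref{ellB}. For $\vartheta\geq1$ it follows from \eqref{crude}, which also gives $|L(|x|)-L(|z|)|\lesssim\beta\log(2\vartheta)$. The same two cases show that $|b^r/r-L|\lesssim\eta^{-1/3}\beta$ everywhere. With \eqref{crude}, this proves (b).

Along a young trajectory, \eqref{H}, \eqref{crude} and \eqref{Lbounds} give
\[\frac d{dt}\log\vartheta=3L+O(\eta^{-1/3}M\beta+\eta)\geq c\beta/\eta-O(\eta),\]
because $\eta^{-1/3}M=\delta/\eta$. Hence $\dot\Theta\geq\alpha c\beta\Theta/\eta-O(\eta M)$. As $\Theta\leq4M$, we obtain
\[\int_0^t\eta^{-1/3}\beta\,\Theta\lesssim\eta^{2/3}M=\delta.\]
Let $y_1,y_2$ be the two logarithms in (B4), and let $F=\eta^{-1/3}\beta\Theta+\eta(1+\bar\beta)$, so that $\int_0^tF\lesssim\delta$. By \eqref{cone}, \eqref{H}, \eqref{crude} and \eqref{ellB},
\[|\dot y_1|\lesssim\bar\beta|y_1|+F,\qquad|\dot y_2|\lesssim\bar\beta|y_1|^\alpha+F.\]
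Thus $|y_1|\lesssim\delta$ and $|y_2|\lesssim\delta^\alpha=\delta_1^2$. This improves (B4).

For an old particle put $\zeta=|z|/r\leq1/M$. Whenever $\zeta\geq1/(2M)$,
\[\dot\zeta\leq-3L\zeta+O(\eta^{-1/3}\beta+\eta^2)\leq O(\eta^2),\]
because $(\eta M)^{-1}=\eta^{-2/5}$ is much larger than $\eta^{-1/3}$. So old particles keep $\vartheta\geq3M/2$. They also satisfy $\frac d{dt}\log r\geq-O(\eta^2)$. By \eqref{needle}, young profile particles in $B_{8h}$ have $\vartheta\lesssim1$. At $t=0$ the same is true of all profile particles in $B_8$. Hence a profile particle can become old only outside $B_{8h}$. Since $h$ decreases, it then stays outside $B_{2h}$. So all profile particles in $B_{2h}$ have $\vartheta\lesssim1$, which improves (B5).

Conditions (B1)--(B5) therefore hold on $[0,T]$, and $T<T_0$. We have proved (a) and (b). By \eqref{H}, \eqref{crude} and \eqref{Lbounds}, $\frac d{dt}\log|Y|\geq-(2+O(\delta_1))\sigma$, while $-\dot h/h=(2+1/T_0)\sigma$. For $|Y|\geq R/2$ we have $|\frac d{dt}\log|Y||\lesssim\beta/\eta+\eta^2\lesssim\eta^2$. This proves (c). The first part of (d) is \eqref{needle}. For the second, take the label $z_0=\ell(t)$, $r_0=\ell(t)^p/2$. By \eqref{needle} it stays young up to time $t$, and $r\xi^\flat\approx e^Sr_0^\alpha\approx a$. Finally, $Z'=q^3Z/z_0\lesssim1$ by (B3). The rest of (e) follows from \eqref{qeq} and (B2) if $\lambda\leq\ell$, and from $|Z|\gtrsim h$ otherwise. This proves Proposition \ref{core}.

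\section{The bootstrap regime}\label{Bootstrap}

Fix $\eta$. From now on $C$ depends only on $\alpha$ and $\eta$. Consider the solutions in Theorem \ref{Stability}, and drop the index $j$. We write $o(1)$ for quantities that tend to zero as $j\to\infty$, uniformly on the time interval considered. Thus $\omega_0-\bar\omega=o(1)$ in $C^\alpha$ on each fixed ball.

Take $k_0\geq3$. By symmetry, the horizontal components of the velocity and of the vorticity vanish on the axis, and the velocity gradient there commutes with every $O_\phi$. Translate space along the axis so that the particle with label $0$ stays at the origin. Call the translated velocity $\hat u$, and put $u=\hat u-\hat u(0,t)$. The flow $Y$ of $u$ still satisfies \eqref{Cauchy}. Let
\[\xi^\flat=\bar\xi\circ Y^{-1},\qquad\omega^\flat=-\xi^\flat Jx.\]

\subsection{Trapped solutions}

The field $g=\hat u-\BS[\chi_{64R}\omega]$ is divergence-free, and it is harmonic in $B_{32R}$. Let $\bar g$ be the meridional part of $\av g$, and let $\Psi=-x\times\int_0^1s\bar g(sx)ds$, so that $\curl\Psi=\bar g$. Define $\xi'$ and $\xi$ by
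\[-\xi'Jx=\curl\curl(\chi_{16R}\Psi),\qquad\xi=-\chi_{64R}\av{\omega^\theta}/r+\xi'.\]
Then $\xi'$ is supported in $\overline{B_{16R}}$ and $\|\xi'\|_{L^\infty}\leq C\|g\|_{L^\infty(B_{20R})}$. In $B_{8R}$, the field $b=b[\xi]$ is the meridional part of $\av u$. Define $L,\sigma,h,a,\beta$ from $b$ as in Section \ref{clock}. We say that the solution is \emph{trapped} on $[0,T]$, where $T<T_*$ and $T\leq T_0$, if on this interval:
\begin{enumerate}
\item[(A1)] $Y(B_R,t)\subset B_{2R}$ and $\|g\|_{L^\infty(B_{20R})}\leq\eps_1$;
\item[(A2)] $|\omega^\theta+r\xi^\flat|\leq\frac\eta2\beta\,(r/|x|)^\alpha$ in $B_{64R}$;
\item[(A3)] $|\nabla u-LD|\leq K_1\beta+1$ in $B_{8R}$;
\item[(A4)] $|\nabla u|\leq K$ outside $B_{8R}$.
\end{enumerate}
We also require $S\geq-1$, which is improved at once by Proposition \ref{core}(a). The constant $\eps_1$ is chosen so that (A1) implies $|\xi'|\leq\frac\eta2\beta r^{\alpha-1}|x|^{-\alpha}$. The remaining parameters are chosen large in the order $K_1$, $k_0$, $K$, $j$. Only $K$ and $j$ depend on $v_0$. \emph{We write $C_1$ for constants that depend only on $\alpha$, $\eta$ and $K_1$.}

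The conditions hold at $t=0$. Once they are improved by a fixed margin, with (A2) improved on $B_{65R}$, they persist a little longer. Indeed, $g$ is continuous in time locally uniformly, and $\nabla u\in C_tL^\infty$. Also $\nabla Y$ is Lipschitz in time with values in $C^\alpha$, so both sides of (A2), divided by $r_0^\alpha$, are uniformly Lipschitz along trajectories. Assume from now on that the solution is trapped.

\begin{lemma}\label{average}
Let $\tilde\beta$ be $\beta$ or $\beta_+$. Suppose that $|\nabla u-\mathcal N(|x|)|\leq C_1\tilde\beta$ in $B_{8R}$, where each matrix $\mathcal N(\rho)$ commutes with every $O_\phi$. Then $|u-\av u|\leq C_1k^{-1}\tilde\beta\,r$ in $B_{8R}$.
\end{lemma}

\begin{proof}
The field $f=u-\av u$ vanishes on the axis, and $|\nabla f|\leq C_1\tilde\beta$. Integrating horizontally, and using that $\rho^\eta\tilde\beta(\rho)$ is nondecreasing, we get $|f|\leq C_1\tilde\beta r$. The function $\phi\mapsto O_\phi^{-1}f(O_\phi x)$ has period $2\pi/k$, mean zero, and derivative at most $C_1\tilde\beta r$.
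\end{proof}

By (A1)--(A3) and this lemma, $U=\chi_{8R}u+(1-\chi_{8R})b$ satisfies \eqref{H} if $k_0$ is large. So Proposition \ref{core} applies. By (c), the flows of $U$ and $u$ agree for $|x_0|\leq3R$. By integrating the first bound in (b),
\begin{equation}\label{Lsplit}
|L(\rho)-\sigma|\leq C\beta(\rho)\quad(\rho\leq h),\qquad|L(\rho)|\leq C\beta(\rho)\quad(\rho\geq h).
\end{equation}

\subsection{The exterior}\label{exterior}

We have $|\nabla u|\leq K+C_1(1+|x|^{-\eta/m})$ everywhere. With the energy bound, this shows that $\hat u$ and $u$ are bounded uniformly in $j$. Particles with $|x_0|\geq R$ remain outside $B_{0.9R}$, where $|\nabla u|\leq K+C_1$. By Lemma \ref{local}, the functions $\nabla Y$, $\omega\circ Y$ and $(\nabla u)\circ Y$ are bounded in $C^\alpha$ on $\{|x_0|\geq R+1\}$, uniformly in $j$. On $\{R+1\leq|x_0|\leq3R-1\}$ the bound is $C_1$, because only (A3) is needed there.

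Since $\bar\omega=0$ outside $B_R$, formula \eqref{Cauchy} gives, for each fixed $\rho\geq3R$,
\begin{equation}\label{extsmall}
\omega=o(1)\quad\text{in }C^\alpha(B_\rho\setminus B_{1.2R}).
\end{equation}
For large $\rho'$, integration by parts in the Biot--Savart law shows that $\hat u-\BS[\chi_{\rho'}\omega]$ is $O((\rho')^{-3/2}\|\hat u\|_{L^2})$ in $C^1(B_{\rho'/4})$. Letting $j\to\infty$ and then $\rho'\to\infty$, we obtain
\begin{equation}\label{farfield}
\hat u-\BS[\chi_\rho\omega]=o(1)\quad\text{in }C^1_{loc}(\Rr^3),\qquad\rho\geq3R.
\end{equation}
Together with (c), this improves (A1). Since the horizontal vorticity vanishes on the axis, \eqref{extsmall} improves (A2) for $|x|\geq1.5R$.

\subsection{The interior}

Consider a particle with $|x_0|\leq3R$. By (c), it lies in $B_h$ exactly on an initial time interval $[0,t_1)$. We put $t_1=0$ if this interval is empty, and $t_1=\infty$ if the particle never leaves. Attach to the particle the quantities
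\[d=h(\min\{t,t_1\}),\qquad\mu=d^{-\nu}=e^{S(\min\{t,t_1\})},\qquad\hat\beta=d^{-\eta/m}=\mu^{1-\alpha}d^\alpha\geq1.\]
We will use the bounded weight
\[\varphi(x,t)=t+\int_0^{|x|/h}\min\{s^\alpha,s^{-\eta/m}\}\frac{ds}s.\]
By (a) and (c), along trajectories
\begin{equation}\label{weight}
\dot\varphi\geq\beta_+,\qquad\int_0^t\beta_+\leq C,\qquad\int_0^t\beta\leq C(|x|/h)^\alpha.
\end{equation}
By \eqref{Lsplit}, $L=\dot\mu/\mu+O(\beta)$. So (b) gives $\frac d{dt}\log(r/\mu)=O(\beta_+)$, and also $\frac d{dt}\log|x|=O(\beta_+)$ after time $t_1$. Therefore
\begin{equation}\label{geometry}
d\approx\max\{|x|,h\},\qquad r\approx\mu r_0,\qquad\beta\approx\hat\beta\,(|x|/d)^\alpha,\qquad\mu r_0^\alpha\approx\beta\,(r/|x|)^\alpha.
\end{equation}
In particular, $d,\mu,\hat\beta$ are comparable for all particles within a small multiple of $d$ from $x$. For such a point $y$, (A3) and (b) give
\begin{equation}\label{nearby}
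|\nabla u(y)-L(|x|)D|\leq C_1\big(\beta_+(|x|)+\hat\beta\,(|y-x|/d)^\alpha\big).
\end{equation}

\begin{lemma}\label{propagator}
The propagator of $\dot V=\nabla u(Y)V$ from time $s$ to time $t\geq s$ has norm at most $C_1\mu(t)/\mu(s)$. For every horizontal unit vector $e$, we have $\mu/C_1\leq|\nabla Ye|\leq C_1\mu$.
\end{lemma}

\begin{proof}
We have $|\nabla u-(\dot\mu/\mu)D|\leq C_1\beta_+$ and $\dot\mu\geq0$. With \eqref{weight}, this gives the upper bounds. While $|x|\leq h/C_1$, with $C_1$ large, we have $|\nabla u-\sigma D|\leq2a\leq2\eta\sigma$. During this period the cone in which the vertical part of $V$ is no larger than its horizontal part $V^h$ is invariant. In that cone, $|\frac d{dt}\log|V^h|-\sigma|\leq C_1\beta_+$. Over the remaining time $\int|\nabla u|\leq C_1$, by (c) and \eqref{weight}. This gives the lower bound.
\end{proof}

\section{Final Estimates}\label{Final}

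\subsection{Regularity along material surfaces}

Let $V_i=(\partial_iY)\circ Y^{-1}$ for $i=1,2$. For a particle $x=Y(x_0,t)$, define
\[N_1=\sup_{\substack{z_0'=z_0\\|x_0'-x_0|\leq c_1d/\mu}}\frac{|\omega(Y(x_0'))-\omega(x)|}{\mu|x_0'-x_0|^\alpha},\qquad N_2=\max_{i=1,2}\sup_{|x'-x|\leq c_0d}\frac{|V_i(x')-V_i(x)|}{\mu\,(|x'-x|/d)^\alpha}.\]
Here $c_0$, and then $c_1$, are small constants depending on $K_1$. By Lemma \ref{propagator}, the pairs in $N_1$ satisfy $|Y(x_0')-x|\leq C_1\mu|x_0'-x_0|\leq c_0d$.

\begin{proposition}\label{striated}
For $|x_0|\leq2R$ we have $N_1+N_2\leq C_1$, and for $|x'-x|\leq c_0d$,
\begin{equation}\label{gradholder}
|\nabla u(x')-\nabla u(x)|\leq C|\omega(x')-\omega(x)|+C_1\hat\beta\,(|x'-x|/d)^\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta>0$ be small. Until the last line, the constants are independent of $\theta$. Let $N_i^*$ be the supremum of $N_i$ over $B(x,2\theta d)$, and set
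\[\cE=\hat\beta N_1^*+(\beta_++\theta^\alpha\hat\beta)N_2^*+\theta^{-\alpha}\hat\beta.\]

\emph{The elliptic estimate.} For a test function $\phi$ supported in $B(x,2\theta d)$,
\[\int\omega\,V_i\cdot\nabla\phi\,dx=\int(\omega\circ Y)\,\partial_i(\phi\circ Y)\,dx_0.\]
Mollify $\omega\circ Y$ in the $i$-th variable at the scale $s/\mu$, where $s\leq\theta d$, and integrate by parts in the mollified term. This bounds the integral by
\[C_1\mu^{2-\alpha}N_1^*\big(s^{\alpha-1}\|\phi\|_{L^1}+s^\alpha\|\nabla\phi\|_{L^1}\big).\]
Apply Lemma \ref{tangential} on $B(x,\theta d)$ to $\tilde u(y)=u(y)-L(|x|)Dy$. By \eqref{nearby}, it gives $[V_i\cdot\nabla\tilde u]_{C^\alpha}\leq C_1\mu d^{-\alpha}\cE$. Write $\mathcal M=\nabla u(x')-\nabla u(x)$. Since
\[\mathcal MV_i(x')=(V_i\cdot\nabla\tilde u)(x')-(V_i\cdot\nabla\tilde u)(x)-\nabla\tilde u(x)(V_i(x')-V_i(x)),\]
we obtain
\begin{equation}\label{MV}
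|\mathcal MV_i(x')|\leq C_1\mu\,\cE\,(|x'-x|/d)^\alpha
\end{equation}
for $|x'-x|\leq\theta d$. For $\theta d\leq|x'-x|\leq c_0d$, the same bound follows directly from \eqref{nearby}.

A symmetric trace-free matrix that vanishes on a plane is zero. So a trace-free matrix is bounded, with an absolute constant, by its antisymmetric part and its restriction to any plane. By Lemma \ref{propagator}, $V_1/\mu$ and $V_2/\mu$ are uniformly independent. Hence
\begin{equation}\label{Mfull}
|\mathcal M|\leq C|\omega(x')-\omega(x)|+C_1\cE\,(|x'-x|/d)^\alpha.
\end{equation}

\emph{The evolution of $N_1$.} A pair of labels admissible at time $t$ was admissible earlier, since $d/\mu$ is nonincreasing. The difference $W=\omega(x')-\omega(x)$ satisfies $\dot W=\nabla u(x')W+\mathcal M\omega(x)$, and $|\omega(x)|\leq C_1\beta_+$. Lemma \ref{propagator}, \eqref{Mfull}, \eqref{weight} and Gr\"onwall's inequality give
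\begin{equation}\label{N1}
N_1(t)\leq C_1+C_1\int_0^t\beta_+\,\cE/\hat\beta\,ds.
\end{equation}

\emph{The evolution of $N_2$.} While two particles satisfy $|x'-x|\leq c_0d$, we have
\[\frac d{dt}\log\frac{|x'-x|}d\geq\hat\beta-C_1\beta_+.\]
Before $t_1$ we have $\hat\beta=a$, and \eqref{nearby} bounds the left side from below by $(1/\nu-2)\sigma-C_1\beta_+-C_1c_0^\alpha a$. This suffices when $c_0$ is small. After $t_1$ we have $\hat\beta\approx\beta_+$, and the inequality follows from \eqref{nearby} and \eqref{Lsplit}.

The difference $W=V_i(x')-V_i(x)$ satisfies $\dot W=\nabla u(x)W+\mathcal MV_i(x')$. Follow the pair backward until either the time is $0$ or $|x'-x|=c_0d$. At that moment the quotient in $N_2$ is at most $C_1$. By Lemma \ref{propagator} and \eqref{MV},
\begin{equation}\label{N2}
N_2(t)\leq C_1+C_1\int_0^te^{-\alpha\int_s^t\hat\beta}\,\cE(s)\,ds.
\end{equation}

\emph{Closing the estimates.} Put $\Lambda=\theta^{-\alpha}$, and let $\bar N_i=\sup e^{-\Lambda\varphi}N_i$ over $|x_0|\leq2R$ and $t\leq T$. These are finite because $T<T_*$. The oscillation of $\varphi$ on $B(x,2\theta d)$ is at most $C\theta^\alpha$. The particles in this ball with labels outside $B_{2R}$ have $N_i\leq C_1$, by Section \ref{exterior}. So $N_i^*\leq C_1e^{\Lambda\varphi}(\bar N_i+1)$. By \eqref{weight}, $\varphi$ increases along trajectories and $\int_0^t\beta_+e^{\Lambda\varphi}\leq\Lambda^{-1}e^{\Lambda\varphi(t)}$. Since $\beta_+\leq C\hat\beta$, inequalities \eqref{N1} and \eqref{N2} give
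\[\bar N_1\leq C_1+\frac{C_1}\Lambda(\bar N_1+\bar N_2),\qquad\bar N_2\leq C_1(\Lambda+\bar N_1)+\frac{C_1}\Lambda\bar N_2.\]
Now fix $\theta$ small in terms of $K_1$. Then $N_1+N_2\leq C_1$ and $\cE\leq C_1\hat\beta$, and \eqref{Mfull} gives \eqref{gradholder}.
\end{proof}

\subsection{Approximate axial symmetry}

We claim that for $|x_0|\leq2R$,
\begin{equation}\label{twoclaims}
|\partial_3Y-Z'(z_0)e_3|\leq C_1\mu r_0^\alpha,\qquad|\nabla Y\,Jx_0-JY|\leq C_1k^{-\alpha}\mu r_0.
\end{equation}
For the first claim, let $x^*=Z(z_0)e_3$ and $W=\partial_3Y-Z'e_3$. Then
\[\dot W=\nabla u(x)W+(\nabla u(x)-\nabla u(x^*))Z'e_3.\]
While $r_0\leq c_1d/\mu$, the last term is at most $C_1\mu r_0^\alpha$, by Proposition \ref{striated} and (e). Lemma \ref{propagator} gives the claim during this period. Afterwards $\mu r_0^\alpha\geq c_1^\alpha\hat\beta\geq c_1^\alpha$. The claim is then equivalent to $|\partial_3Y|\leq C_1\mu r_0^\alpha$, which Lemma \ref{propagator} propagates.

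For the second claim, the curve $\gamma(\phi)=O_\phi^{-1}Y(O_\phi x_0)$ has period $2\pi/k$, and $\gamma'(0)=\nabla Y\,Jx_0-JY$. Over one period the label moves horizontally by at most $2\pi r_0/k\leq Cd/(k\mu)$. The bound on $N_2$ shows that $\gamma'$ oscillates by at most $C_1k^{-\alpha}\mu r_0$. Since $\gamma'$ has mean zero, the claim follows.

Now write $\omega_0=-\bar\xi Jx_0+(\omega_0-\bar\omega)$ in \eqref{Cauchy}. The second term has horizontal part $o(1)r_0^\alpha$ and vertical part $\omega_0^z=o(1)$. By \eqref{twoclaims}, \eqref{profile} and \eqref{geometry},
\begin{equation}\label{vort}
|\omega-\omega^\flat-\omega_0^z(x_0)Z'(z_0)e_3|\leq\eps\,\beta\,(r/|x|)^\alpha,\qquad|\omega^\flat|\leq C\beta\,(r/|x|)^\alpha,
\end{equation}
where $\eps=C_1k^{-\alpha}+o(1)$. Every point of $B_{1.5R}$ has its label in $B_{2R}$. So for large $k_0$ and $j$, this completes the improvement of (A2).

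We also need Lemma \ref{average} with $\tilde\beta=\beta$. Let $|x|\leq h/C_1$, with $C_1$ large. Then $r_0\leq c_1d/\mu$, so $|Z(z_0)|\leq C_1|x|$. Also $|x_0|\leq|x|/h$, by (c). By \eqref{vort} and (e), $|\omega(x)-\omega(0)|\leq C_1\beta$. Hence $|\nabla u(x)-\nabla u(0)|\leq C_1\beta$, by \eqref{gradholder}. In the rest of $B_{8R}$ we have $\beta_+\leq C_1\beta$, and we use (A3). Lemma \ref{average} now gives $|u-\av u|\leq\beta r$ if $k_0$ is large.

By \eqref{vort} and \eqref{extsmall}, we have in $B_{8R}$
\begin{equation}\label{vort2}
|\omega-\omega^\flat|\leq\eps\beta+o(1),\qquad|\omega|\leq C\beta+o(1).
\end{equation}
Stokes' theorem on horizontal discs gives $|\av{u^\theta}|\leq(C\beta+o(1))r$. With (b), we arrive at
\begin{equation}\label{vel}
|u-LDx|\leq(C\beta+o(1))|x|,\qquad|u^r-Lr|\leq C\beta r,\qquad|u^z+2Lz|\leq C\beta|x|.
\end{equation}
The constants $C$ in \eqref{vort2} and \eqref{vel} do not depend on $K_1$. This is what will allow us to improve (A3).

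\subsection{The Lipschitz bound}

\begin{lemma}\label{modulus}
There is $\gamma_0=\gamma_0(\alpha,\eta)>0$ such that $|\omega^\flat(x')-\omega^\flat(x)|\leq C\beta(|x|)\theta^{\gamma_0}$ whenever $\theta=|x'-x|/|x|\leq1/2$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is small and, after exchanging the points, that $x$ is a profile particle. Put $\varsigma=\theta^{\gamma_1}$, where $\gamma_1\leq1/2$ is a small constant. If $r\leq\varsigma|x|$ or $|x|\leq\varsigma h$, then (d) and \eqref{vort} bound both values by $C\beta(\varsigma+\varsigma^{p-1})^\alpha$, and we are done.

Otherwise follow both particles backward. Let $t_2\leq t$ be the first time at which $|x|\geq\varsigma h$. By (c), \eqref{Lsplit} and \eqref{weight}, $\int_{t_2}^t|L|\leq C\log(1/\varsigma)$. So at time $t_2$ we have $r\geq\varsigma^C|x|$. At that time we also have $|z|\geq|x|/C$. This follows from (d) if $t_2>0$, and from the shape of $\operatorname{supp}\bar\xi$ if $t_2=0$.

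Apply the interior log-Lipschitz estimate for the div--curl system on $B(x,|x|/2)$, using \eqref{vort2} and \eqref{vel}. It shows that $y=\log(|x|/|x'-x|)$ satisfies $|\dot y|\leq C|L|+C\beta_+y$ as long as $y\geq2$. Thus
\[y(t_2)\geq C^{-1}\log(1/\theta)-C\log(1/\varsigma).\]
If $\gamma_1$ is small, it follows that $|x'-x|\leq\varsigma\min\{r,|z|\}$ at time $t_2$.

Before $t_2$ the first particle has $r\leq C|z|$, by (d). As long as the ratios $r'/r$ and $z'/z$ lie in $[1/2,2]$, \eqref{vel} and \eqref{Lsplit} bound the derivatives of their logarithms by $C\beta$. By \eqref{weight}, $\int_0^{t_2}\beta\leq C\varsigma^\alpha$. So $r_0'/r_0$ and $z_0'/z_0$ are $1+O(\varsigma^\alpha)$. By \eqref{profile}, $|\bar\xi(x_0')-\bar\xi(x_0)|\leq C\varsigma^\alpha r_0^{\alpha-1}$. At time $t$ we have $r\,r_0^{\alpha-1}\leq C\beta$ and $|Jx'-Jx|\leq\varsigma r$. The lemma follows.
\end{proof}

Let $0<\rho=|x|\leq1.5R$ and $\tilde u(y)=u(y)-L(\rho)Dy$. Put $A(s)=(\psi_s*\nabla\tilde u)(x)$, where $\psi$ is the mollifier of the appendix. By \eqref{vel} and (b), $|A(\rho/2)|\leq C\beta+o(1)$. By \eqref{moll} and $\Delta\tilde u=-\curl\omega$, and then Lemma \ref{modulus} and \eqref{vort2},
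\[|sA'(s)|\leq C\operatorname*{osc}_{B(x,s)}\omega\leq C\beta\big((s/\rho)^{\gamma_0}+\eps\big)+o(1),\qquad s\leq\rho/2.\]
For small fixed $\theta$, \eqref{gradholder} gives $|\nabla\tilde u(x)-A(\theta\rho)|\leq C\beta+C_1\theta^\alpha\beta+o(1)$. Altogether,
\[|\nabla u-LD|\leq\big(C+C\eps\log(1/\theta)+C_1\theta^\alpha\big)\beta+o(1).\]
Choose $\theta$ with $C_1\theta^\alpha\leq1$, and then $k_0$ so that $\eps\log(1/\theta)\leq1$ for large $j$. The right side is then at most $C\beta+o(1)$.

Next, $\|\omega\|_{L^1(B_{3R})}\leq C$ by \eqref{vort2}. So \eqref{extsmall} and \eqref{farfield}, with $\rho=3R$, give
\begin{equation}\label{middle}
|\nabla u|\leq C+o(1)\quad\text{on each bounded subset of }\{|x|\geq1.5R\}.
\end{equation}
Since $\beta\approx1$ for $1.5R\leq|x|\leq8R$, we have $|\nabla u-LD|\leq C\beta+o(1)$ in all of $B_{8R}$. This improves (A3) if $K_1\geq2C$.

\subsection{Conclusion}

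It remains to improve (A4). Let $v$ be the solution with datum $v_0$. Take
\[K=C+\|\nabla\bar u\|_{L^\infty}+\sup_{t\leq T_0}\|\nabla v\|_{L^\infty}+2,\]
with $C$ from \eqref{middle}. Suppose that, along a subsequence, the solutions are trapped on $[0,t_j]$ and $|\nabla u^j(x_j,t_j)|>K-1$ with $|x_j|\geq8R$. By \eqref{middle}, $|x_j|\to\infty$.

Return to the original frame, which differs from ours by a bounded translation, and center the $j$-th solution at this point. Extend it past $t_j$ as a constant in time. By Section \ref{exterior}, these fields are eventually bounded in $C^{1,\alpha}$ on each ball, with a bound independent of the ball. They are bounded in $L^2$, and their time derivatives are bounded in $H^{-3}$. So a subsequence converges in $C_tC^1_{loc}$. On $[0,\lim t_j]$ the limit is a $C^{1,\alpha}\cap L^2$ solution of \eqref{E}. Because $\bar u$ and $v_0$ decay at infinity, its datum is either $0$ or a translate of $v_0$. By uniqueness the limit is $0$ or a translate of $v$. This contradicts the choice of $K$.

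Thus for large $j$ the solution is trapped on every $[0,T]$ with $T<T_*$ and $T\leq T_0$. Proposition \ref{core} excludes $T=T_0$, so $T_*\leq T_0$.

Finally, let $v_0=0$, so that $K$ depends only on $\alpha$ and $\eta$. Then \eqref{vort2} and (A4) give \eqref{pointwise} and $\|\omega\|_{L^\infty}\leq Ca$. For large $k_0$ and $j$, \eqref{vort2} and (d) give $\|\omega\|_{L^\infty}\geq a/C$. By the Beale--Kato--Majda criterion, the increasing function $a$ tends to infinity at $T_*$. By (a),
\[-\frac d{dt}\frac1a=\frac{\eta\sigma}{T_0a}\in\Big[\frac1{T_0},\frac{2p^2}{T_0}\Big].\]
Integrating from $t$ to $T_*$ gives \eqref{rate}. This proves Theorem \ref{Stability}.

\appendix
\section{Appendix: Local Regularity}

Let $\psi\in C_c^\infty(B_1)$ be radial and nonnegative, with integral one, and write $\phi_s=s^{-3}\phi(\cdot/s)$. There is a radial $\tilde\psi\in C_c^\infty(B_1)$ with $\nabla\tilde\psi=-y\psi$. Hence
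\begin{equation}\label{moll}
s\partial_s\psi_s=(\Delta\tilde\psi)_s.
\end{equation}
In this appendix, implicit constants depend only on $\alpha$.

\begin{lemma}\label{tangential}
Let $B$ be a ball of radius $s_0$. Let $u\in C^1(2B)$ be divergence-free with curl $\omega$, and let $V\in C^\alpha(2B)$. Suppose that
\[\Big|\int\omega\,V\cdot\nabla\phi\Big|\leq H\big(s^{\alpha-1}\|\phi\|_{L^1}+s^\alpha\|\nabla\phi\|_{L^1}\big)\]
for all $\phi\in C_c^\infty(2B)$ and $0<s\leq s_0$. Then, with the norms on the right taken over $2B$,
\[[V\cdot\nabla u]_{C^\alpha(B)}\lesssim H':=H+\|\nabla u\|_{L^\infty}\big([V]_{C^\alpha}+s_0^{-\alpha}\|V\|_{L^\infty}\big).\]
\end{lemma}

\begin{proof}
Let $f=V\cdot\nabla u$, $y\in B$, $s\leq s_0$ and $\phi\in C_c^\infty(B_1)$. In $((\Delta\phi)_s*f)(y)$, replace $V$ by the constant vector $V(y)$. This costs at most $C_\phi H's^\alpha$. Use $\Delta u=-\curl\omega$, and move all derivatives onto the test function. We obtain a sum of terms of the form
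\[\pm s^2\int\omega_l(x)\,V(y)\cdot\nabla_x\big[(\partial_n\phi_s)(y-x)\big]dx.\]
Replace $V(y)$ by $V(x)$, at the same cost, and apply the hypothesis. This gives $|(\Delta\phi)_s*f|\leq C_\phi H's^\alpha$ in $B$. Take $\phi=\tilde\psi$ and $\phi=\partial_n\tilde\psi$, and integrate \eqref{moll} over $(0,s)$ and $(s,s_0)$ respectively. We find $|f-\psi_s*f|\lesssim H's^\alpha$ and $|\nabla(\psi_s*f)|\lesssim H's^{\alpha-1}$ in $B$. To compare $f$ at two points, let $s$ be half their distance.
\end{proof}

\begin{lemma}\label{local}
Let $u$ be a solution on $[0,T]$, $T\leq T_0$, possibly in a moving frame, and let $B$ be a unit ball. Suppose that $|\nabla u|\leq K'$ on $Y(B,t)$ for $t\leq T$. Then $\nabla Y$, $\omega\circ Y$ and $(\nabla u)\circ Y$ are bounded in $C^\alpha(\frac12B)$ in terms of $\alpha$, $K'$ and $\|\omega_0\|_{C^\alpha(B)}$.
\end{lemma}

\begin{proof}
On $B$ we have $|(\nabla Y)^{\pm1}|\leq e^{K'T_0}$. So the image of a ball $B(x_0,s)\subset B$ contains $B(Y(x_0),e^{-K'T_0}s)$, and $Y^{-1}$ is Lipschitz there. Define
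\[[f]_*=\sup_{x,y\in B}\operatorname{dist}(\{x,y\},\partial B)^\alpha\frac{|f(x)-f(y)|}{|x-y|^\alpha}.\]
The interior Schauder estimate for the div--curl system, followed by \eqref{Cauchy}, gives
\[[(\nabla u)\circ Y]_*\leq C'(1+[\omega\circ Y]_*)\leq C''(1+[\nabla Y]_*),\]
with constants of the stated type. Now apply Gr\"onwall's inequality to $\partial_t\nabla Y=((\nabla u)\circ Y)\nabla Y$.
\end{proof}

\end{document}
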